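\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
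\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\DR}{\mathrm{DR}}
\renewcommand{\det}{\mathrm{det}}

\title[Geometric and algebraic modularity]{On the equivalence of geometric and algebraic modularity for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field, $p$ a prime unramified in $F$, and $\rho:G_F\to\GL_2(\overline{\F}_p)$ a continuous, irreducible, totally odd representation. Diamond and Sasaki conjectured that, for a weight $(k,l)$ with $k\geq 2$ in the minimal cone, $\rho$ comes from a mod $p$ Hilbert modular form of that weight exactly when it is modular of that weight in the sense of Buzzard, Diamond and Jarvis. We prove this conjecture in full. The prime $p=2$ is allowed, and there is no Taylor--Wiles hypothesis and no condition on $\rho$ at $p$. The main step is a vanishing theorem for coherent cohomology, which we deduce from the \'etale cohomology of the generic fibre.
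\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The weight part of Serre's Conjecture describes the weights of the modular forms giving rise to a two-dimensional mod $p$ representation of $G_\Q$. One may use either reductions of forms in characteristic zero or, as Edixhoven did \cite{Ed}, sections of line bundles on a modular curve in characteristic $p$. In weight at least two the choice does not matter, because such sections lift.

Over a totally real field $F\neq\Q$ in which $p$ is unramified, the two choices lead to two notions. Let $\Sigma$ be the set of embeddings of $F$ and let $\rho:G_F\to\GL_2(\overline{\F}_p)$ be irreducible. Following Buzzard, Diamond and Jarvis \cite{BDJ}, one calls $\rho$ \emph{algebraically modular} of weight $(k,l)\in\Z_{\geq2}^\Sigma\times\Z^\Sigma$ if it occurs in the cohomology of a Shimura set or curve with the corresponding coefficients. Following Diamond and Sasaki \cite{DS1}, one calls it \emph{geometrically modular} of weight $(k,l)$ if it comes from a section of the corresponding line bundle on a Hilbert modular variety in characteristic $p$. Put
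\[
\Xi_{\min}^+=\{k\in\Z_{\geq1}^\Sigma\mid pk_\tau\geq k_{\mathrm{Fr}^{-1}\circ\tau}\text{ for all }\tau\in\Sigma\}.
\]
According to \cite[Conjecture 7.5.2]{DS1}, algebraic modularity implies geometric modularity, and the converse holds for $k\in\Xi_{\min}^+$. The first implication is proved in \cite[\S6]{DS2}.

The closest earlier work on the converse is that of Siqi Yang \cite{Ya}. She proved it when $p\geq\max\{5,[F:\Q]\}$ splits completely, and when $F$ is quadratic and $p\geq5$ is inert, with a restriction on the image of $\rho$ if $p=5$. She also treated the weights with $p(k_\tau-2)>k_{\mathrm{Fr}^{-1}\circ\tau}-2$ for $p\geq[F:\Q]$. For the remaining small weights her argument uses the Buzzard--Diamond--Jarvis conjecture, hence modularity lifting. Kansal, Levin and Savitt \cite[\S1.1]{KLS} report that Deding Yang and Siqi Yang have announced local-global compatibility in the weights $2\leq k_\tau\leq p+1$ when $p$ is inert. We prove the whole conjecture.

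\begin{thmx}\label{thmA}
Let $p$ be any prime, $F$ a totally real field in which $p$ is unramified, and $\rho:G_F\to\GL_2(\overline{\F}_p)$ a continuous, irreducible, totally odd representation. Let $k\in\Xi_{\min}^+\cap\Z_{\geq2}^\Sigma$ and $l\in\Z^\Sigma$. If $\rho$ is geometrically modular of weight $(k,l)$, then it is algebraically modular of weight $(k,l)$.
\end{thmx}

No modularity lifting theorem is used. In particular the theorem covers $p=2$, dihedral $\rho$, and $\rho$ whose restriction at a prime above $p$ is a twist of an extension of the trivial character by the cyclotomic one. We do not treat the version for ramified $p$ proposed in \cite{DS2}.

Under a mild hypothesis we can lift all forms of small weight without changing the level. As in \cite{CT}, call $\rho$ \emph{decomposed generic} if there is a prime $\ell\neq p$, totally split in $F$, such that at each $w\mid\ell$ the representation $\rho$ is unramified and the ratio of its Frobenius eigenvalues is not $\ell^{\pm1}$. This holds if $p>2$ and the image of $\rho$ is not solvable \cite[\S7.1]{CT}. The notation below is recalled in \S\ref{ss:hmf}.

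\begin{thmx}\label{thmB}
Suppose that $\rho$ is decomposed generic, $U$ is sufficiently small, and $2-p\leq k_\tau\leq p+1$ for all $\tau$. Then
\[
H^j\big(\overline Y,\CA^{k,l}(-D)\big)_{\m}=0\qquad\text{for }j>\#\{\tau\mid k_\tau\leq1\}.
\]
In particular, if $2\leq k_\tau\leq p+1$ for all $\tau$, then every form in $S_{k,l}(U;\overline{\F}_p)_\m$ lifts to characteristic zero in the same weight and level (after a twist, if the weight is not paritious).
\end{thmx}

The proof has two parts. For small weights we add a Steinberg local system at an auxiliary prime $\ell$, and prove that higher coherent cohomology then vanishes. We argue by induction over the quaternionic Shimura varieties attached to Goren--Oort strata \cite{TX}. If vanishing fails, restriction to divisors and a study of the de Rham complex show that Frobenius is bijective on the dual of the highest nonzero group. This produces an \'etale class on the special fibre below the middle degree. Prismatic cohomology shows that the class survives on the generic fibre. There the cohomology vanishes, as one sees by reducing modulo $\ell$.

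For big weights we restrict a form to a divisor or divide it by a Hasse invariant, and repeat until the weight is small. A computation in the Grothendieck group shows that the resulting Serre weights are Jordan--H\"older factors of the original weight, up to one harmless exception. Only this last step uses the minimal cone.

Restriction to strata is the method of \cite{DK} and of \cite{Ya} for big weights. The use of an auxiliary split prime follows \cite{CS,CT}. The link between specialisation of \'etale classes and torsion in prismatic cohomology is studied in \cite{LL}.

\subsection*{Structure of the paper}
Section~\ref{s:geom} collects the geometry and proves the vanishing on the generic fibre. Section~\ref{s:van} proves the coherent vanishing theorem. Section~\ref{s:mod} deduces Theorems~\ref{thmA} and~\ref{thmB}.

\subsection*{Notation}
We assume $F\neq\Q$ and put $\F=\overline{\F}_p$. We identify $\Sigma$ with $\coprod_{v\mid p}\Sigma_v$, where $\Sigma_v$ is the set of embeddings $\CO_F/v\to\F$, and write $\tau+1$ for $\mathrm{Fr}\circ\tau$. Absolute Frobenius is denoted by $\phi$.

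A \emph{module} is a nonzero finite-dimensional algebraic representation $M$ of $\GL_2$ over $\F$. Its \emph{height} $h(M)$ is its largest weight for $\SL_2$. For a power $Q$ of $p$, we write $M^{(Q)}$ for the Frobenius twist, and call a simple module \emph{$Q$-restricted} if its height is less than $Q$. By Steinberg's theorem the simple modules are the $L\otimes P^{(Q)}$ with $L$ simple and $Q$-restricted and $P$ simple. We write $M_{[\tau]}$ for the pullback of $M$ to $\GL_2(\CO_F/p)$ along $\tau$.

Let $S^n=\Sym^n\F^2$. In the Grothendieck ring put $S^{-1}=0$ and $S^n=-\det^{n+1}S^{-n-2}$ for $n<-1$. Comparing characters gives the following identities (\emph{cf.}\ \cite{Re}):
\begin{align}
S^n(S^a)^{(Q)}&=S^{n+aQ}+\det^QS^{n-Q}(S^{a-1})^{(Q)},\label{I1}\\
S^n(S^a)^{(Q)}&=S^{n-Q}(S^{a+1})^{(Q)}+\det^{n+1-Q}S^{Q(a+2)-n-2},\label{I2}\\
S^{Qt+n}&=S^n(S^t)^{(Q)}+\det^{n+1}S^{Q-2-n}(S^{t-1})^{(Q)}.\label{I3}
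\end{align}

\section{Geometric Hilbert modular forms}\label{s:geom}

\subsection{Hilbert and quaternionic forms}\label{ss:hmf}
We use the conventions of \cite[\S2]{Ya}. Let $U$ be a sufficiently small level prime to $p$. Let $Y$ be the Hilbert modular variety of level $U$ over $\F$, and $\overline Y$ a smooth projective toroidal compactification with boundary $D$. We take $\overline Y$ to be a finite \'etale quotient of compactified PEL moduli spaces. The de Rham cohomology of the universal abelian variety gives rank two bundles $\CV_\tau$, with determinants $\delta_\tau$ and Hodge lines $\omega_\tau$. Put
\[
\CA^{k,l}=\bigotimes_\tau\omega_\tau^{k_\tau}\delta_\tau^{l_\tau},\qquad S_{k,l}(U;\F)=H^0(\overline Y,\CA^{k,l}(-D)).
\]
After a twist by a character of the determinant, $\CA^{k,l}$ lifts Hecke-equivariantly to a line bundle $\mathcal L^k$ in characteristic zero \cite[\S\S2.3, 2.5]{Ya}. Finitely many characters suffice for all weights, and we assume that they are trivial on $\det U$.

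Let $B$ be the quaternion algebra over $F$ that is split at all finite places and at no more than one infinite place. Let $M^B(U,V)$ be $H^0$ of its Shimura set, or $H^1$ of its Shimura curve, with coefficients in $V$. Let $\m$ be the ideal generated by $T_w-\mathrm{tr}\,\rho(\mathrm{Frob}_w)$ and $\mathrm{Nm}(w)S_w-\det\rho(\mathrm{Frob}_w)$ for almost all $w$. Geometric modularity means that $S_{k,l}(U;\F)_\m\neq0$ for some $U$. To prove algebraic modularity it suffices to show that, for some $U$,
\[
M^B(U,V_{k,l+1})_\m\neq0,\qquad\text{where }V_{k,l+1}=\bigotimes_\tau(\det^{l_\tau+1}S^{k_\tau-2})_{[\tau]}.
\]

\subsection{Goren--Oort stratification}
Fix a CM quadratic extension $F'/F$ in which $v\mid p$ splits if $|\Sigma_v|$ is even and is inert otherwise. Starting from $Y$ and repeatedly passing to the base of a Goren--Oort divisor, one obtains a finite family $\mathscr X$ of smooth varieties. Each $X\in\mathscr X$ is the special fibre of a quaternionic Shimura variety. If $X\neq Y$, then $X$ is projective, and we put $\overline X=X$ and $D=\varnothing$.

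Let $\Lambda\subset\Sigma$ be the set of split real places of $X$. We call them \emph{legs}, and put $r=|\Lambda|=\dim X$. Let $\Sigma_X$ be the union of the $\Sigma_v$ that meet $\Lambda$. For a leg $i$, let $a\geq1$ be minimal with $i+a\in\Lambda$, and put $i^+=i+a$ and $q_i=p^a$. The leg preceding $i$ is $i^-$.

\begin{theorem}[Tian--Xiao]\label{TX}
Let $X\in\mathscr X$.
\begin{enumerate}
\item For $\tau$ above a prime at which the quaternion algebra splits, there is a rank two bundle $\CV_\tau$ on $\overline X$, with determinant $\delta_\tau$. For $i\in\Lambda$ there is a line subbundle $\omega_i\subset\CV_i$. We have $\CV_{\tau+1}=\phi^*\CV_\tau$ for $\tau\notin\Lambda$, and exact sequences
\begin{equation}\label{conj}
0\to(\delta_i\omega_i^{-1})^p\to\CV_{i+1}\to\omega_i^p\to0\qquad(i\in\Lambda).
\end{equation}
\item Let $i\in\Sigma_v$ be a leg. The composite $\omega_{i^+}\to\CV_{i^+}\to\omega_i^{q_i}$ vanishes on a smooth divisor $Z_i$ disjoint from $D$. There is a morphism $\pi:Z_i\to X'$, where $X'\in\mathscr X$ has legs $\Lambda-\{i,i^+\}$. If $i^+=i$, it is an isomorphism identifying the bundles away from $v$. If $i^+\neq i$, it identifies the remaining $\omega_j$, and $\pi^*\CV'_\tau=\CV_\tau$ for $\tau\notin\{i+1,\dots,i^+\}$. In that case $Z_i$ is the bundle of lines in $\CV_i'$, and $\omega_i$ is the tautological line.
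\item A finite \'etale cover of $X$ is finite \'etale over the special fibre of a smooth PEL Shimura variety over $W(\F)$. The latter is a Hilbert--Blumenthal moduli space if $X=Y$, and a unitary Shimura variety for $F'/F$ otherwise. On the cover, $\CV_\tau$ is the summand of $\CH^1_{\mathrm{dR}}$ cut out by $\tau$ (in the unitary case, by an idempotent and either extension of $\tau$ to $F'$). The maps in \textup{(i)} come from Frobenius and Verschiebung, and Kodaira--Spencer gives $\Omega^1(\log D)=\bigoplus_{i\in\Lambda}\omega_i^2\delta_i^{-1}$.
\end{enumerate}
The data in \textup{(i)} and \textup{(ii)} are compatible with the prime-to-$p$ Hecke action.
\end{theorem}

This is \cite[Theorems 5.2 and 5.8]{TX} for divisors, together with the construction in their proof. See also \cite[\S3.3]{LT} for the comparison of bundles and \cite[\S2.7]{Ya} for the descent from unitary Shimura varieties. In that construction every $\CV_\tau$ is the reduction of a lattice in the isocrystal of the original Hilbert--Blumenthal abelian variety. All the identifications come from Frobenius and powers of $p$, so they commute with prime-to-$p$ isogenies.

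A \emph{weight} on $X$ is a family $(\lambda_i,b_i,E_i)_{i\in\Lambda}$, where $\lambda_i,b_i\in\Z$ and $E_i$ is a module. We identify it with the bundle
\[
\CF=\bigotimes_{i\in\Lambda}\omega_i^{\lambda_i+1}\delta_i^{b_i-1}\otimes E_i(\CV_{i+1}),
\]
and put $c_i=p\,h(E_i)$. Thus $\CA^{k,l}$ has $\lambda=k-1$, $b=l+1$ and $c=0$. By \eqref{conj}, $E_i(\CV_{i+1})$ is filtered by twists of the line bundles $\omega_i^j$ with $|j|\leq c_i$. When $c_i=0$ we may and do take $E_i$ trivial. Twisting by $\CO(Z_i)$ adds $q_i$ to $\lambda_i$ and subtracts $1$ from $\lambda_{i^+}$.

\begin{lemma}\label{push}
Let $i\in\Sigma_v$ be a leg with $c_i=0$, and put $e=q_i(\lambda_{i^+}+1)-\lambda_i$. Then $R\pi_*(\CF|_{Z_i})$ is a vector bundle placed in degree $0$ if $i^+=i$ or $e>0$. Otherwise it is zero if $e=0$, and a vector bundle placed in degree $1$ if $e<0$.
\begin{enumerate}
\item If $v$ has at least three legs, this bundle is a weight on $X'$. The numbers $\lambda_j,c_j,q_j$ at the remaining legs are unchanged, except that
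\[
q'_{i^-}=q_{i^-}q_iq_{i^+},\qquad c'_{i^-}=c_{i^-}+q_{i^-}(|e|-1+q_ic_{i^+}).
\]
For $e>0$, the line bundles at $i$ and $i^+$ contribute $\delta_i^{b_i+q_ib_{i^+}+\lambda_i-q_i}\Sym^{e-1}\CV'_i$.
\item If $v$ has at most two legs, this bundle is the part of $\CF$ away from $v$ times a bundle that becomes trivial on a finite \'etale cover of $X'$. The cover does not depend on $\CF$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $Z_i$ we have $\omega_{i^+}=(\delta_i\omega_i^{-1})^{q_i}$. So for $i^+\neq i$ the line bundles at $i$ and $i^+$ have total degree $e-1$ on the fibres, and we apply the projection formula. For (ii), a bundle isomorphic to one of its Frobenius pullbacks is trivial on a finite \'etale cover, by Lang's theorem. This applies to every $\delta_\tau$, to the $\CV'_\tau$ above $v$ if $v$ has two legs, and to $\omega_i|_{Z_i}$ if $v$ has one.
\end{proof}

\subsection{An auxiliary prime}
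Let $\ell\neq p$ be a prime that splits completely in $F'$ and is prime to the level. Put $\St=\ker(\F_p[\mathbb P^1(\F_\ell)]\to\F_p)$. It is spanned by the differences $[x]-[y]$ of distinct points, which form a single $\SL_2(\F_\ell)$-orbit. One such difference is the sum of two others, so $\St$ has no coinvariants. Hence
\begin{equation}\label{noinv}
(\St^\vee)^{\SL_2(\F_\ell)}=0.
\end{equation}
Let $\WW$ be the local system on $X$ attached to the representation $\St_\ell=\bigotimes_{w\mid\ell}\St$ of $\mathrm{PGL}_2(\CO_F/\ell)$. It is compatible with the maps $\pi$. We write
\[
\HH^j(\CF)=H^j(\overline X,\CF(-D)\otimes\WW).
\]
For $X=Y$, cohomology with coefficients in $\WW$ or $\WW^\vee$ means equivariant cohomology of a smooth toroidal compactification of the $\mathrm{PGL}_2(\CO_F/\ell)$-cover. The stabilisers are $\ell$-groups, so the usual finiteness and duality theorems hold.

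\begin{proposition}\label{betti}
Let $\mathcal X$ be the geometric generic fibre of one of the PEL Shimura varieties in Theorem~\ref{TX}, of dimension $r$, and let $\LL$ be an $\F_p$-local system on $\mathcal X$. For all but finitely many $\ell$ as above, $H^j(\mathcal X,\LL\otimes\WW^\vee)=0$ for $j<r$.
\end{proposition}

\begin{proof}
Descend to $\overline\Q$ and choose a place above $\ell$. For large $\ell$ the moduli space is smooth there and $\LL$ extends to a local system. The universal $\ell$-divisible group is built from groups $H_w$ of height two, one for each $w\mid\ell$. Exactly $r$ of them have dimension one, and the others are \'etale or multiplicative. By the Serre--Tate theorem and \cite{Il1}, the $r$ groups $H_w[\ell]$ of dimension one define a smooth map to a product of stacks of truncated Barsotti--Tate groups. Each factor is smoothly covered by a modular curve.

We use the K\"unneth formula and the perverse exactness of nearby cycles \cite[\S4]{Il2}. Locally in the smooth topology, $R\Psi(\LL\otimes\WW^\vee)$ is a local system times an exterior product of $r$ copies of the complex $K=R\Psi\St^\vee$ on a modular curve. The complex $K[1]$ is perverse. The geometric monodromy group of a supersingular residue disc is $\SL_2(\F_\ell)$. Indeed, the modular curve of full level $\ell$ over $\Z[\zeta_\ell]$ has reduced special fibre and a single point above each supersingular point \cite[\S\S13.7--13.8]{KM}. By \eqref{noinv}, the supersingular stalks of $K$ lie in degrees $\geq1$.

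Stratify the special fibre by the set $T$ of $w$ at which $H_w$ is supersingular. We have shown that the restriction of $R\Psi(\LL\otimes\WW^\vee)$ to each stratum lies in perverse degrees $\geq r$. Each stratum is affine: on its closure the Hodge bundles at $w\in T$ are torsion, so the product of the other Hasse invariants is a section of an ample bundle. By Artin's theorem the compactly supported cohomology of each stratum vanishes below degree $r$. This settles the proper case.

In the Hilbert case, first take the derived direct image to the minimal compactification, which preserves perverse degrees $\geq r$. The cusps lie in the ordinary stratum, which is affine, and the same argument applies.
\end{proof}

\section{Cohomology vanishing}\label{s:van}

Let $\CF$ be a weight on $X$. Call a leg $i$ \emph{long} if $\lambda_i>q_i$. Put $t_i=1$ if $i^-$ is long and $t_i=0$ otherwise, and let $\nu(\CF)=\#\{i\mid\lambda_i\leq0\}$.

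\begin{definition}
The weight $\CF$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] If $i$ is long, then $c_i=0$ and $\lambda_i+t_i\leq2q_i$.
\item[(A2)] If $i$ is not long, then $|\lambda_i|+c_i+t_i\leq q_i$ and $\lambda_i-c_i>-q_i$.
\item[(A3)] If all legs above a prime are long, they all have $q_i=p$ and $\lambda_i=2p-1$.
\end{itemize}
\end{definition}

Long legs are allowed only for the sake of the induction.

\begin{theorem}\label{van}
Let $X\in\mathscr X$. Let $\CN$ be a vector bundle on $X$ that is trivial on a finite \'etale cover, with $\CN=\CO$ if $X=Y$. For all but finitely many $\ell$ split in $F'$, and for every admissible $\CF$, we have $\HH^j(\CF\otimes\CN)=0$ for $j>\nu(\CF)$.
\end{theorem}

The proof occupies this section and is by induction on $r$, the case $r=0$ being clear. By Serre duality the assertion is a vanishing in low degrees. By Hochschild--Serre it may therefore be checked on a finite \'etale Galois cover. We replace $X$ by a cover as in Theorem~\ref{TX}(iii) on which $\CN$ and all $\delta_\tau$ are trivial. Each $Z_i$ is then pulled back from a finite \'etale cover of $X'$, so the induction hypothesis applies to it. We exclude finitely many $\ell$ accordingly, and finitely many more in \S\ref{ss:generic}.

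For a sheaf or complex $\CC$, let $a(\CC)$ be the largest $j$ with $\HH^j(\CC)\neq0$. Let $s\geq0$ be the least integer such that $a(\CF)\leq s$ for all admissible $\CF$ with $\nu(\CF)=0$.

\subsection{Weight shifting}

\begin{lemma}\label{layer}
In the situation of Lemma~\ref{push}, assume \textup{(A1)} and \textup{(A2)} away from $i,i^+$, and \textup{(A3)} away from $v$. If $v$ has at least three legs, assume also that
\begin{equation}\label{dagger}
|e|+q_ic_{i^+}+t_i\leq q_iq_{i^+}.
\end{equation}
Let $\nu'$ be the number of legs $j\neq i,i^+$ with $\lambda_j\leq0$. Then $a(\CF|_{Z_i})\leq\nu'+1$. If $e\geq0$ or $i^+=i$, then $a(\CF|_{Z_i})\leq\nu'$.
\end{lemma}

\begin{proof}
By induction it suffices to show that the weight on $X'$ is admissible. Only the leg $j=i^-$ in case (i) of Lemma~\ref{push} needs checking. We have $|\lambda_j|+c_j+t_j\leq q_j(1+t_i)$, and \eqref{dagger} gives $c_j'\leq c_j+q_j'-q_j(1+t_i)$. Hence $|\lambda_j|+c_j'+t_j\leq q'_j$. The inequality $\lambda_j-c_j'>-q_j'$ follows from (A2) if $t_i=0$, and from $\lambda_j>0$ if $t_i=1$.
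\end{proof}

\begin{lemma}\label{down}
Let $\CF$ be admissible with at least one long leg. There is a long leg $i$ such that $a(\CF|_{Z_i})\leq\nu(\CF)$ and $\CF(-Z_i)$ is admissible. Moreover $\nu(\CF(-Z_i))\leq\nu(\CF)$, and the long legs of $\CF(-Z_i)$ are the other long legs of $\CF$.
\end{lemma}

\begin{proof}
Suppose first that some long $i$ has $i^+$ not long. Then $|\lambda_{i^+}|+c_{i^+}+1\leq q_{i^+}$, and $e=q_i\lambda_{i^+}-(\lambda_i-q_i)$ with $1\leq\lambda_i-q_i\leq q_i-t_i$. So \eqref{dagger} holds, and $e<0$ only if $\lambda_{i^+}\leq0$. Apply Lemma~\ref{layer}.

Otherwise we are in the situation of (A3) at some $v$, and we take any $i\in\Sigma_v$. Then $e=2p^2-2p+1>0$. If $v$ has at most two legs, Lemma~\ref{layer} applies. If not, \eqref{I3} with $Q=p^2$ shows that the composition factors of $S^{e-1}$ have the form $L\otimes P^{(p^2)}$ with $h(L)\leq p^2-2$ and $h(P)\leq1$. The second factor gives $P(\CV'_{i+2})$, which we filter using $\omega_{i+2}$. This changes $\lambda_{i+2}$ by at most one, and $t_{i+2}=0$ on $X'$. At $i^-$ we have $q'=p^3$, $c'\leq p^3-2p$ and $\lambda+t\leq2p$. So all graded pieces are admissible with the same $\nu$.

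In both cases the assertions about $\CF(-Z_i)$ are immediate from the definition.
\end{proof}

\begin{proposition}\label{amp}
For every admissible $\CF$ we have $a(\CF)\leq\max\{s,\nu(\CF)\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{down} we may assume that no leg is long, and we may assume $\nu=\nu(\CF)\geq1$. If $\lambda_i\leq0$ and $c_i>0$, filter $E_i(\CV_{i+1})$ by line bundles. The pieces are admissible, and $\nu$ does not increase. So assume that $c_i=0$ whenever $\lambda_i\leq0$.

Let $\lambda_i\leq0$. The number $e$ attached to $\CF(Z_i)$ is $q_i\lambda_{i^+}-(\lambda_i+q_i)$, where $0\leq\lambda_i+q_i\leq q_i$. If $\lambda_{i^+}\geq1$, then $0\leq e\leq q_i\lambda_{i^+}$. If $\lambda_{i^+}\leq0$, then $|e|\leq q_i(1-\lambda_{i^+})\leq q_iq_{i^+}$. In either case Lemma~\ref{layer} gives $a(\CF(Z_i)|_{Z_i})\leq\nu-1$, whence
\begin{equation}\label{up}
a(\CF)\leq\max\{a(\CF(Z_i)),\nu\}.
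\end{equation}
This estimate remains valid if $\lambda_i=-q_i$.

If we can choose $i$ with $\lambda_{i^+}\neq1-q_{i^+}$, then $\CF(Z_i)$ is admissible without long legs, and $\nu$ has not increased. If we cannot, then $\lambda_j=1-q_j$ for all legs $j$ above some prime. Apply \eqref{up} successively at $i,i^+,\dots,i^-$ above this prime. After the first step the leg being treated always has $\lambda_j=-q_j$, and at the end all these $\lambda_j$ are zero. This weight is again admissible with the same $\nu$.

Filtering lowers the number of legs with $c_i>0$, and the other steps raise the bounded quantity $\sum\lambda_i$. So the process ends at weights with $\nu=0$.
\end{proof}

It remains to prove that $s=0$. \emph{From now on we assume $s\geq1$.} For $n\in[0,p-1]^{\Sigma_X}$ put
\[
\CS_n=\bigotimes_{\tau\in\Sigma_X}\Sym^{n_\tau}\CV_\tau,\qquad
\CB_n=\bigotimes_{i\in\Lambda}\omega_i^{-n_i}\otimes\bigotimes_{\tau\in\Sigma_X-\Lambda}\Sym^{n_\tau}\CV_\tau,
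\]
and $\CA_n=\CB_n^\vee\otimes\Omega^r(\log D)$. These symmetric powers are self-dual, so $\CA_n$ is an admissible weight with $\lambda_i=n_i+1$.

\begin{lemma}\label{serre}
There is an $n$ with $\HH^s(\CA_n)\neq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{down}, $\HH^s(\CF)\neq0$ for an admissible $\CF$ with $\nu=0$ and no long legs. Write $\lambda_i=\lambda_i'+pu$ with $1\leq\lambda_i'\leq p$. The surjection $\Sym^u\CV_{i+1}\to\omega_i^{pu}$ exhibits $\CF$ as a quotient of the admissible weight with data $(\lambda_i',E_i\otimes S^u)$ at $i$. The kernel is filtered by admissible weights with $\nu\leq1$, so it has no $\HH^{s+1}$. We may thus assume $\lambda_i\leq p$ for all $i$. Now pass to composition factors of the $E_i$, and use $c_i<q_i$ and Steinberg's theorem.
\end{proof}

\subsection{De Rham complexes}
Write $\Omega_i=\omega_i^2\subset\Omega^1(\log D)$. Integrability of the Gauss--Manin connection on $\CV_i$ shows that $\Omega_i$ generates a differential ideal. For $I\subset\Lambda$, let $\Omega_I^\bullet$ be the quotient of $\Omega^\bullet(\log D)$ by the ideals generated by $\Omega_j$ for $j\notin I$. The bundles $\CV_\tau$ and $\omega_i^p$, and $\omega_j$ for $j\notin I$, have integrable connections with values in $\Omega^1_I$. For a bundle $\CG$ built from these, let $\DR_I(\CG)$ be $\CG\otimes\Omega_I^\bullet$ placed in degrees $[-|I|,0]$. Put $\DR=\DR_\Lambda$. If $j\notin I$ and the power of $\omega_j$ in $\CG$ is $\omega_j^{\lambda+1}$, we call $\lambda$ the \emph{value} of $j$.

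We use two operations. First, for $j\in I$ and $0\leq u<p$ there is a triangle
\begin{equation}\label{split}
\DR_{I-j}(\CG\omega_j^{u+2})\to\DR_I(\CG\otimes\Sym^u\CV_j)\to\DR_{I-j}(\CG\omega_j^{-u})[1].
\end{equation}
This is the Bernstein--Gelfand--Gelfand construction in one direction. To obtain it, filter by the Hodge filtration of $\Sym^u\CV_j$ together with the ideal generated by $\Omega_j$. The intermediate graded pieces are acyclic, because $1,\dots,u$ are invertible. We call this \emph{splitting} $j$. We give $j$ the sign $+$ in the first term and the sign $-$ in the last.

Second, for $j\notin I$, \eqref{conj} gives a horizontal exact sequence
\begin{equation}\label{carry}
0\to\CG\omega_j^{-p}\to\CG\otimes\CV_{j+1}\to\CG\omega_j^p\to0.
\end{equation}
We call the factor $\CV_{j+1}$ a \emph{carry} from $j$ to $j+1$. A carry arriving at $\tau$ is absorbed as follows.
\begin{itemize}
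\item If $\tau\in\Lambda-I$, the Hodge filtration changes its value by $\pm1$. We keep its sign.
\item If $\tau\in I$ and no other factor involves $\CV_\tau$, we split $\tau$ with $u=1$.
\item If $\tau\notin\Lambda$ and the factor there is $\Sym^u\CV_\tau$ with $u<p$, we pass to the composition factors of $S^u\otimes S^1$. These are twists of $S^{u'}$ with $u'<p$, or $(S^1)^{(p)}$. The last one is a carry from $\tau$ to $\tau+1$.
\end{itemize}

\begin{proposition}\label{dR}
For every $n$ we have $a(\DR(\CS_n))\leq s$.
\end{proposition}

\begin{proof}
Split all legs with $n_i\geq1$. Their values satisfy $2\leq|\lambda|\leq p$, and the shift of each piece is its number of minus signs. Use \eqref{carry} to remove the values outside $[1-p,p]$, absorbing each carry at once.
\begin{itemize}
\item A value $\lambda\in\{-p,-p-1\}$ is replaced by $\lambda+p$ with sign $-$ and a carry, and by $\lambda+2p$ with sign $+$ and shift $[-1]$.
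\item The value $p+1$ is replaced by $1$ with sign $+$ and a carry, and by $1-p$ with sign $-$ and shift $[1]$.
\end{itemize}
The shift remains equal to the number of minus signs.

No place sends two carries. To see this, consider the first moment at which one does. Until then each place has received at most one carry. A place outside $\Lambda$ sends a carry only on receiving one. A leg that has just sent a carry has value $0$ if it has received none, and value $0$ or $\pm1$ otherwise. So its value stays in $\{0,\pm1\}\subset[1-p,p]$, a contradiction.

Thus each place receives at most one carry, no other values arise, and the process ends. A leg with sign $+$ that has received no carry has value at least $2$, so legs with sign $+$ always have positive value. Finally split the remaining legs with $u=0$. We have built $\DR(\CS_n)$ by extensions from complexes $\CF[b]$ with $\CF$ admissible and $b\geq\nu(\CF)$. Proposition~\ref{amp} finishes the proof.
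\end{proof}

\subsection{The action of Frobenius}
Define $n'$ by $n'_{\tau+1}=n_\tau$. Theorem~\ref{TX}(i) gives a horizontal inclusion $\phi^*\CB_n\to\CS_{n'}$, and the Hodge filtration gives a surjection $\CS_{n'}\to\CB_{n'}$. Let $\Phi:\CB_n\to\CB_{n'}$ be the resulting $p$-linear map.

\begin{proposition}\label{frob}
The map $\Phi$ is injective on $H^{r-s}(\overline X,\CB_n\otimes\WW^\vee)$.
\end{proposition}

\begin{proof}
Put $\varepsilon_\tau=1$ if $\tau$ is a leg with $n_\tau=p-1$, and $\varepsilon_\tau=0$ otherwise. Let $m=n-\varepsilon$ and
\[
\CC=\DR\Big(\CS_{m'}\otimes\bigotimes_i\omega_i^{p\varepsilon_i}\Big),\qquad\CT=\CA_{m'}\otimes\bigotimes_i\omega_i^{p\varepsilon_i}\subset\CC^0.
\]
The Serre dual of $\Phi$ is a composite $\CA_{n'}\to\CT\to\CC\to\CA_n$. The first map is dual to multiplication by the lines $\omega_i^{-p}\subset\CV_{i+1}$ with $\varepsilon_i=1$. The last is the projection given by \eqref{conj}, followed by the Cartier operator. We show that each of the three maps is surjective on $\HH^s$.

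\emph{Step 1: the map $\CC\to\CA_n$.} We compute the cohomology sheaves of $\phi_*\CC$ (\emph{cf.}\ \cite{Og}). Locally choose a horizontal generator $x_i$ of $\omega_i^{-p}\subset\CV_{i+1}$, and a lift $y_i$ of a horizontal generator of the quotient. Then $\nabla y_i=x_i\eta_i$ for a closed form $\eta_i$. By Katz's theorem \cite[Theorem 3.2]{Ka}, the $p$-curvature is, up to sign, the Frobenius pullback of the Kodaira--Spencer map. So the Cartier operator sends $\eta_i$ to a generator of $\Omega_i$.

Filter $\CC$ by the degree in the $y_i$ and apply the Cartier isomorphism. The first differential of the spectral sequence sends $y_i^ux_i^{m_i-u}$ to $uy_i^{u-1}x_i^{m_i-u+1}\eta_i$. Since $m_i<p$, its cohomology is spanned by the classes
\[
\prod_{i\in J}x_i^{m_i}\prod_{i\notin J}y_i^{m_i}\eta_i\qquad(J\subset\Lambda),
\]
multiplied by horizontal sections of the other factors. These are cocycles, so the spectral sequence degenerates. Hence $\CH^{-j}(\phi_*\CC)$ is filtered by weights indexed by the $J$ with $|J|=j$. They are obtained from $\CA_n$ by changing $\lambda_i$ to $\varepsilon_i-m_i-1\in[1-p,0]$ for $i\in J$. The same holds after twisting by $-D$.

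These weights are admissible with $\nu=j$, and $\CH^0=\CA_n$. Proposition~\ref{amp} gives $\HH^{s+1}(\tau^{<0}\CC)=0$, as required.

\emph{Step 2: the map $\CA_{n'}\to\CT$.} This is a product of maps, one for each $i$ with $\varepsilon_i=1$. Take first those with $i+1\notin\Lambda$. Each is induced by the surjection $\Sym^{p-1}\CV_{i+1}\to\Sym^{p-2}\CV_{i+1}\otimes\omega_i^p$, whose kernel is $\omega_i^{p-p^2}$. The resulting kernels are admissible with $\nu\leq1$, so they have no $\HH^{s+1}$.

For the other $i$, the map is multiplication by the equation of $Z_i$. These $i$ are the long legs of $\CT$, which is admissible by $(*)$ below. So Lemma~\ref{down} applies.

\emph{Step 3: the map $\CT\to\CC$.} Let $I=\{i\in\Lambda\mid m_i'=0\}$ and split the other legs. This filters $\CC$ by complexes $\CC_J$, where $J\subset\Lambda-I$ is the set of minus signs. The values are $\pm(m_i'+1)+p\varepsilon_i$. We have $\CT\subset\CC_\varnothing\subset\CC$.

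Call a leg $i$ \emph{critical} if its value is $-p$ and $i+1\in\Lambda$. As in Proposition~\ref{dR}, replace a critical value by $0$ with a carry and by $p$ with shift $[-1]$. Repeat, and at the end split the remaining legs. Since $m'_{i+1}\leq p-2$ for every leg $i$, a leg preceded by a leg can become critical only by receiving a carry. So each leg receives at most one carry, and a leg that has sent one keeps the value $0$. We claim:
\begin{itemize}
\item[$(*)$] Each resulting piece is $\CF[b]$, where $\CF$ is admissible, $b$ is the number of minus signs, and $b\geq\nu(\CF)$.
\end{itemize}
Indeed, all values lie in $[-p,2p]$, and those with sign $+$ are positive. If $i$ is long, then $q_i=p$ and $\varepsilon_i=1$. In that case $m'_{i+1}=p-2$ and $i+1$ receives no carry, so $\lambda_{i+1}\in\{\pm(p-1),1,2p-1\}$. This gives (A1), (A3), and (A2) at the legs with $q_i=p$. If $q_i>p$, then $c_i\leq q_i-2p$ because $m'_{i+1}\leq p-2$, and (A2) follows again.

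By Proposition~\ref{amp} and $s\geq1$, a piece with $b\geq1$ has no $\HH^s$. Hence $\HH^s(\CT)\to\HH^s(\CC_\varnothing)$ is surjective. It remains to show that $\HH^s(\CC_J)=0$ for $J\neq\varnothing$, and we use induction on $|J|$.

If $\CC_J$ has no critical leg, all its pieces have $b\geq1$. If $i$ is critical, \eqref{carry} gives a triangle $\CC_J\to\CC'\to\CC_{J-i}[1]$. All pieces of $\CC'$ have value $0$ at $i$, so $\HH^s(\CC')=0$. Therefore
\[
\HH^s(\CC_J)=\operatorname{coker}\big(\HH^s(\CC'[-1])\to\HH^s(\CC_{J-i})\big).
\]
For $|J|>1$ this is zero by induction. For $J=\{i\}$, the top term of $\CC'[-1]$ contains $\CT\omega_i^{-p}\omega_{i+1}=\CT(-Z_i)$, which maps to $\CT$ by the natural inclusion. So it suffices that $\HH^s(\CT(-Z_i))\to\HH^s(\CT)$ be surjective. By Step 2 we may replace $\CT$ by $\CA_{n'}$. That weight has $\lambda_i=q_i=p$, so $e=p\lambda_{i+1}>0$ and \eqref{dagger} holds. Lemma~\ref{layer} gives $\HH^s(\CA_{n'}|_{Z_i})=0$.
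\end{proof}

\subsection{Comparison with the generic fibre}\label{ss:generic}
Put $j=r-s$ and take $n$ as in Lemma~\ref{serre}. Let $N$ be the order of Frobenius acting on the embeddings of $F'$. Let $\CS$ and $\CB$ be the direct sums of the bundles $\CS_n$ and $\CB_n$ over the $N$ shifts $n,n',n'',\dots$. Then $\Phi$ acts on $\CB$, and we have an exact sequence of \'etale sheaves
\[
0\to\CU\to\CB\xrightarrow{\Phi-1}\CB\to0.
\]
The space $H^j(\overline X,\CB\otimes\WW^\vee)$ is nonzero and finite-dimensional, and $\Phi$ is injective on it. So it has a nonzero fixed vector, which lifts to a class $x\in H^j(\overline X,\CU\otimes\WW^\vee)$.

We claim that
\begin{equation}\label{open}
x|_X\neq0,\qquad H^u(X,\CS\otimes\Omega^\bullet_X\otimes\WW^\vee)=0\quad\text{for }u<j,
\end{equation}
where $\Omega_X^\bullet$ is in its usual degrees. The second assertion holds on $\overline X$, with logarithmic poles, by Proposition~\ref{dR} and duality. In the Hilbert case, both assertions pass to $X$ by the higher Koecher principle \cite[Theorem 2.5]{La}. It says that, for canonical extensions of automorphic bundles, restriction from $\overline X$ to $X$ is bijective in degrees $<r-1$ and injective in degree $r-1$.

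Let $C$ be the completion of $\overline\Q_p$. Let $\mathcal X$ be the smooth lift of $X$ to $\CO_C$ that is finite \'etale over the PEL moduli space.

\begin{lemma}\label{prism}
There are an $\F_p$-local system $\LL$ on $\mathcal X_C$, depending on $n$ but not on $\ell$, and a map $\CU|_X\to R\Psi\LL$ that is injective on $H^j(X,-\otimes\WW^\vee)$.
\end{lemma}

\begin{proof}
We work over the prism $(A_{\inf},(\xi))$ with quotient $\CO_C$. The first prismatic cohomology of the universal abelian scheme is a locally free $F$-crystal, and the cokernel of its Frobenius is locally free modulo $\xi$ \cite[\S4]{ALB}. It has rank two summands whose de Rham realisations are the $\CV_\tau$. Frobenius maps each summand to the next, and the cokernel has rank $0$, $1$ or $2$. Where the rank is $2$, divide Frobenius by $\xi$.

Forming symmetric powers, tensor products and the sum over the $N$ shifts, we get an effective $F$-crystal $\mathcal E$. Its de Rham realisation modulo $p$ is $\CS\otimes_\F\CO_C/p$, because the abelian scheme is defined over $W(\F)$. Let $\LL$ be its \'etale realisation modulo $p$. In the Hilbert case this is the local system attached to a Serre weight, and in the proper case it is algebraic by GAGA.

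Let $\CM$ be the complex of \'etale sheaves on $X$ given by the prismatic cohomology of $\mathcal E/p$. It is a derived $t$-complete complex of $\CO_C^\flat$-modules with a Frobenius $\varphi$, where $t=\varphi^{-1}(\xi)$. We use the comparison theorems of \cite{BS}, extended to coefficients in \cite[\S6]{GR}.
\begin{itemize}
\item[(a)] Up to a Frobenius twist of the scalars, $\CM/t$ is $\CS\otimes\Omega_X^\bullet\otimes_\F\CO_C/p$, and $\CM\otimes^L\F$ is $\CS\otimes\Omega_X^\bullet$ with its crystalline Frobenius.
\item[(b)] The derived fixed points $\CM[1/t]^{\varphi=1}$ are $R\Psi\LL$.
\end{itemize}
In (b), formal and algebraic nearby cycles agree by \cite[Theorem 3.5.13]{Hu}.

The map $\CM^{\varphi=1}\to(\CM\otimes^L\F)^{\varphi=1}$ is an isomorphism. Indeed, $\varphi$ is topologically nilpotent on $t\CO_C^\flat\otimes\CM$ and locally nilpotent on $(\m_{C^\flat}/t)\otimes^L\CM$. The Frobenius of $\CS\otimes\Omega_X^\bullet$ factors as $\CS\otimes\Omega_X^\bullet\to\CB\to\CS\otimes\Omega_X^\bullet$, and the composite in the other order is $\Phi$. Hence $\CM^{\varphi=1}=\CU|_X$, and (b) gives the required map.

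Put $M=R\Gamma(X,\CM\otimes\WW^\vee)$. By (a) and \eqref{open}, $M/t$ has no cohomology below degree $j$. By completeness the same holds for $M$, and $H^j(M)$ has no $t$-torsion. So
\[
H^j(X,\CU\otimes\WW^\vee)=H^j(M)^{\varphi=1}\longrightarrow H^j(M)[1/t]
\]
is injective. This map factors through $H^j(X,R\Psi\LL\otimes\WW^\vee)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{van}]
There are finitely many $n$. Applying Proposition~\ref{betti} to the direct images of the corresponding $\LL$, we may assume that $H^j(\mathcal X_C,\LL\otimes\WW^\vee)=0$, since $j<r$. If $X$ is proper, this group is $H^j(X,R\Psi\LL\otimes\WW^\vee)$. Lemma~\ref{prism} then gives $x=0$, a contradiction.

In the Hilbert case, let $K$ be the restriction to $\overline X$ of the derived direct image of $\LL$ from $\mathcal X_C$ to the integral toroidal compactification. It extends $R\Psi\LL$, and $H^j(\overline X,K\otimes\WW^\vee)=0$ by proper base change.

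The map $\CU|_X\to\CH^0(K)|_X$ extends to $\overline X$, for the following reason. By Serre--Tate theory the monodromy group of an ordinary residue disc is the full upper unipotent subgroup of $\GL_2(\CO_F/p)$, whose invariants in a Serre weight form a line. So on the ordinary locus, $\CH^0(K)$ is the local system built from the \'etale quotient of the $p$-torsion. By Mumford's construction this extends across $D$ to a lisse subsheaf of $\CH^0(K)$. The sheaf $\CU$ is also lisse near $D$, because the Hasse invariants do not vanish there. A map of lisse sheaves on a dense open subset of a normal variety extends.

It follows that $x|_X$ maps to zero in $H^j(X,R\Psi\LL\otimes\WW^\vee)$. This contradicts \eqref{open} and Lemma~\ref{prism}. Hence $s=0$, and Proposition~\ref{amp} gives the theorem.
\end{proof}

\section{Algebraic and geometric modularity}\label{s:mod}

We return to the varieties $X\in\mathscr X$ themselves, with their Hecke actions. On each $X$, all the bundles produced by repeated use of Lemma~\ref{push}(ii) are trivial on one finite \'etale cover. We may therefore fix a large $\ell$ for which Theorem~\ref{van} holds for all $X$ and all these bundles. We omit the primes above $\ell$ from $\m$.

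\subsection{Euler characteristics}
For a representation $V$ of $\GL_2(\CO_F/p)$ over $\F$, put
\[
\mu(V)=\epsilon^{-1}\dim M^B(U,V\otimes\St_\ell)_\m,
\]
where $\epsilon=1$ if $B$ is definite and $\epsilon=2$ otherwise. Since $\rho$ is irreducible, the functor $M^B(U,-)_\m$ is exact. So $\mu$ extends to a linear form on the Grothendieck ring $G_0$ of $\GL_2(\CO_F/p)$. For a weight $\CF$ on $X$, put
\[
M_i=\det^{b_i}S^{\lambda_i-1}E_i^{(p)},\qquad[\CF]=\prod_{i\in\Lambda}(M_i)_{[i]}\in G_0.
\]
Thus $[\CA^{k,l}]=V_{k,l+1}$. Write $\chi(\CF)=\sum_j(-1)^j\dim\HH^j(\CF)_\m$.

\begin{lemma}\label{euler}
For every weight $\CF$ on $Y$ we have $\chi(\CF)=\mu([\CF])$.
\end{lemma}

\begin{proof}
By filtering we may assume $\CF=\CA^{k,l}$. Suppose first that all $k_\tau\geq3$. After twisting, both $\CA^{k,l}$ and $\St$ lift to characteristic zero, and the localised Euler characteristic is the same on both fibres. In characteristic zero the $\omega_\tau$ are nef and their product is big. So the higher cohomology vanishes by the Kawamata--Viehweg theorem. The dimension of $H^0$ is $\mu(V_{k,l+1})$ by the Jacquet--Langlands correspondence \cite[\S\S2.5--2.6]{Ya}.

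For general $k$, compare the two filtrations on $\CF\omega_\tau^p\otimes\CV_{\tau+1}$. They express $\chi(\CF)$ through its values at weights in which $(k_\tau,k_{\tau+1})$ is increased by $(p,1)$, $(p,-1)$ or $(2p,0)$. The classes $[\CF]$ satisfy the same relation, by \eqref{I1} with $a=1$. Applying it once for each $\tau$ raises every $k_\tau$ by at least $p-1$. So we reduce to the first case.
\end{proof}

Let $\CN$ be a Hecke-equivariant bundle on $X$ of the kind fixed above. Let $\gamma\in G_0$ involve only the primes without legs. We call $(X,\CN,\gamma)$ \emph{calibrated} if
\[
\chi(\CF\otimes\CN)=\mu([\CF]\gamma)\qquad\text{for all weights }\CF\text{ on }X.
\]
Lemma~\ref{euler} says that $(Y,\CO,1)$ is calibrated. The bundle $\CN$ is trivial on the fibres of $\pi:Z_i\to X'$, so it descends to $X'$.

\begin{lemma}\label{calib}
Let $(X,\CN,\gamma)$ be calibrated and let $i\in\Sigma_v$ be a leg.
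\begin{enumerate}
\item If $v$ has at least three legs, then $(X',\CN,\gamma)$ is calibrated.
\item Suppose that $v$ has at most two legs. Let $\CF_v$ be the part above $v$ of a weight with $c_i=0$ and $R^1\pi_*(\CF_v|_{Z_i})=0$. Then
\[
\big(X',\ \CN\otimes\pi_*(\CF_v|_{Z_i}),\ ([\CF_v]-[\CF_v(-Z_i)])\gamma\big)
\]
is calibrated.
\end{enumerate}
\end{lemma}

\begin{proof}
For a weight $\CG$ on $X$ we have $\chi(\CG\otimes\CN|_{Z_i})=\mu\big(([\CG]-[\CG(-Z_i)])\gamma\big)$. This gives (ii). For (i), a weight $\CF'$ on $X'$ pulls back to $\CG|_{Z_i}$, where $\CG$ has the same data as $\CF'$ and the trivial bundle at $i$ and $i^+$. Then $M_i=M_{i^+}=\det S^{-2}=-1$, so $[\CG]=[\CF']$. Also $[\CG(-Z_i)]=0$, because this weight has $\lambda_{i^+}=0$.
\end{proof}

\subsection{Grothendieck group relations}
For a dominant weight $\beta=(\beta_1,\beta_2)$ of $\GL_2$, let $L(\beta)$ be the simple module of highest weight $\beta$. Put
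\[
\nabla(\beta)=\det^{\beta_2}S^{\beta_1-\beta_2},\qquad T(\beta)=\det^{\beta_2}(S^1)^{\otimes(\beta_1-\beta_2)}.
\]
Write $M\preceq M'$ if every composition factor of $M$ is one of $M'$. The composition factors of $T(\beta)$ are all the $L(\beta')$ with $\beta'\leq\beta$.

\begin{definition}
Given modules $(M_i)_{i\in\Lambda}$, let $W((M_i))$ be the set of Serre weights $\bigotimes_i(L_i)_{[i]}$, with $L_i$ simple and $q_i$-restricted, for which there are dominant $\beta_i$ such that
\[
L_i\otimes L(\beta_{i^+})^{(q_i)}\preceq M_i\otimes T(\beta_i)\qquad\text{for all }i\in\Lambda.
\]
For a weight $\CF$ with all $\lambda_i\geq1$, we denote this set by $W(\CF)$.
\end{definition}

The set is a product over the primes $v$. It records the Serre weights that can be reached from $\CF$ by the following operations.

\begin{lemma}\label{moves}
None of the following operations enlarges $W$.
\begin{enumerate}
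\item Replacing $M_i$ by $M_i'\preceq M_i$.
\item Deleting the leg $i^+\neq i$ and replacing $M_i$ by $M_i\otimes M_{i^+}^{(q_i)}$.
\item If $M_i=M_i'\otimes P^{(q_i)}$ with $P$ simple, replacing $M_i$ by $M_i'$ and then tensoring the module at $i^+$ with $P$.
\item If $M_i=\det^bS^n$ with $n\geq q_i$, replacing $M_i$ by $\det^bS^{n-q_i}$ and then tensoring the module at $i^+$ with $S^1$.
\end{enumerate}
Moreover $W((M_i))$ contains all Jordan--H\"older factors of $\bigotimes_i(M_i)_{[i]}$.
\end{lemma}

\begin{proof}
In each case we start from a solution $(\beta_i)$ for the new modules and produce one for the old. Case (i) is clear. In (ii), every factor of $T(\beta_i)\otimes M_i\otimes M_{i^+}^{(q_i)}$ is a factor of $L\otimes(L(\beta)\otimes M_{i^+})^{(q_i)}$ for some factor $L\otimes L(\beta)^{(q_i)}$ of $T(\beta_i)\otimes M_i$. Take $\beta_{i^+}=\beta$. In (iii), add the highest weight of $P$ to $\beta_{i^+}$.

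In (iv), write $q=q_i$. By the Clebsch--Gordan rule, if $\det^aS^m$ is a term of $\det^bS^{n-q}\otimes T(\beta)$, then $\det^aS^{m+q}$ is a term of $\det^bS^n\otimes T(\beta)$. By \eqref{I3}, $\det^aS^m$ is a sum of at most two terms $R\otimes(S^t)^{(q)}$ with $h(R)<q$, and $\det^aS^{m+q}$ contains the corresponding terms $R\otimes(S^{t+1})^{(q)}$. So we can replace $\beta_{i^+}$ by some $\beta'\geq\beta_{i^+}+(1,0)$. Then $S^1\otimes T(\beta_{i^+})\preceq T(\beta')$, as required. The arguments for (iii) and (iv) also apply when $i^+=i$.

For the last assertion, use (i) and (iii) repeatedly to make all modules simple and restricted, keeping the given factor of the tensor product. Then take $\beta_i=0$.
\end{proof}

\begin{proposition}\label{JH}
Let $k\in\Xi_{\min}^+\cap\Z_{\geq2}^\Sigma$ and $\sigma=\bigotimes_v\sigma_v\in W(\CA^{k,l})$. For each $v$, either $\sigma_v$ is a Jordan--H\"older factor of the $v$-part of $V_{k,l+1}$, or $\sigma_v$ is a character and $\sigma_v\otimes\bigotimes_{\tau\in\Sigma_v}S^{p-1}_{[\tau]}$ is such a factor.
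\end{proposition}

\begin{proof}
Identify $\Sigma_v$ with $\Z/f\Z$. Put $q=p^f$, $n_\tau=k_\tau-2$ and $s_\tau=h(L_\tau)$. For a power $Q$ of $p$, the distinct classes $L\cdot\nabla(\beta)^{(Q)}$ with $L$ simple and $Q$-restricted form a basis of the Grothendieck ring of $\GL_2$. We say that such a class \emph{occurs} in another if its coefficient is positive.

By the Clebsch--Gordan rule and \eqref{I3}, all coefficients of $M_\tau T(\beta_\tau)$ for $Q=p$ are non-negative. After increasing the $\beta_\tau$, we may therefore assume that $L_\tau\nabla(\beta_{\tau+1})^{(p)}$ occurs in $M_\tau T(\beta_\tau)$ for all $\tau$. Put $t_\tau=h(L(\beta_\tau))$. The condition says that the central characters match and that there are integers
\begin{equation}\label{ineq}
m_\tau\in\{pt_{\tau+1}+s_\tau,\ pt_{\tau+1}+2p-2-s_\tau\}\quad\text{with}\quad|m_\tau-n_\tau|\leq t_\tau.
\end{equation}
The matching of central characters gives $m_\tau\equiv n_\tau+t_\tau\bmod2$. Keeping the central characters of the $\beta_\tau$ fixed, choose a solution with $\sum t_\tau$ minimal.

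We claim that $t_\tau\leq m_\tau+n_\tau$ for all $\tau$. This is clear for $f=1$. Suppose that $f>1$ and $t_\tau\geq m_\tau+n_\tau+2$. Since $k\in\Xi_{\min}^+$,
\[
n_{\tau-1}\leq p(n_\tau+2)-2\leq pt_\tau-2,\qquad\text{so}\qquad t_{\tau-1}\geq m_{\tau-1}-n_{\tau-1}\geq s_{\tau-1}+2.
\]
Replace $t_\tau$ by $t_\tau-2$, and $m_{\tau-1}$ by $m^*=pt_\tau-2-s_{\tau-1}$. Then $m^*<m_{\tau-1}$ and $m^*+t_{\tau-1}\geq pt_\tau>n_{\tau-1}$. So \eqref{ineq} still holds, against minimality.

By the claim and the Clebsch--Gordan rule, $L_\tau\nabla(\beta_{\tau+1})^{(p)}$ occurs in $M_\tau\nabla(\beta_\tau)$. Put $L=\bigotimes L_\tau^{(p^\tau)}$ and $M=\bigotimes M_\tau^{(p^\tau)}$, with $0\leq\tau<f$. Expanding one factor at a time, we see that every $M\nabla(\beta)$ has non-negative coefficients for $Q=q$, and that $L\nabla(\beta_0)^{(q)}$ occurs in $M\nabla(\beta_0)$.

We finish with a variant of the multiplicity formula of Chastkofsky and Jantzen (see \cite{Hum}). Let $c_\beta(y)$ be the coefficient of $L\nabla(\beta)^{(q)}$ in a class $y$, and put $\theta(y)=\sum_\beta c_\beta(y\nabla(\beta))$. Then $\theta(M)>0$, and
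\[
\theta(yz^{(q)})=\sum_{\beta,\beta'}c_{\beta'}(y\nabla(\beta))\,[z\nabla(\beta'):\nabla(\beta)]=\theta(yz).
\]
These sums are finite, as one sees from heights and central characters. So replacing a simple module $L'\otimes P^{(q)}$ by $L'\otimes P$ changes neither $\theta$ nor the restriction to $\GL_2(\F_q)$. Hence $\theta(L')\neq0$ for a $q$-restricted simple $L'$ whose restriction is a factor of that of $M$.

Choose $\beta$ with $c_\beta(L'\nabla(\beta))\neq0$, and let $t$ be the height of $L(\beta)$. Then $(q-1)t\leq h(L')-h(L)\leq q-1$. If $t=0$, then $L'$ and $L$ differ by a power of $\det^{q-1}$. If $t=1$, then $L$ is a character, and $L'$ and $L\otimes S^{q-1}$ differ by a power of $\det^{q-1}$. These are the two alternatives.
\end{proof}

\subsection{Big weights}

\begin{proposition}\label{big}
Let $(X,\CN,\gamma)$ be calibrated, and let $\CF$ be a weight on $X$ with $\lambda_i\geq1$ and $c_i<q_i$ for all $i$. If $\HH^0(\CF\otimes\CN)_\m\neq0$, then $\mu(\sigma\gamma)\neq0$ for some $\sigma\in W(\CF)$.
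\end{proposition}

\begin{proof}
We use induction on $\dim X$, then on $\sum(\lambda_i+c_i)$, then on $\sum c_i$. By Lemma~\ref{moves}(i) we may assume that the $E_i$ are simple.

Suppose that some $i$ has $c_i>0$ and $\lambda_i+c_i>q_i$. Let $(S^u)^{(Q)}$, with $1\leq u<p$ and $Q=p^a$, be the first non-trivial factor in the Steinberg decomposition of $E_i^{(p)}$. Then $c_i\leq q_i-Q$, so $\lambda_i>Q$. The sequence
\[
0\to\Sym^{u-1}\CV_{i+a}\otimes(\delta_i\omega_i^{-1})^Q\to\Sym^u\CV_{i+a}\to\omega_i^{uQ}\to0
\]
filters $\CF$ by two weights to which the induction hypothesis applies. By \eqref{I1} their modules at $i$ add up to $M_i$, and we conclude by Lemma~\ref{moves}(i).

So we may assume that every leg either has $\lambda_i+c_i\leq q_i$, or is long with $c_i=0$. If no leg is long, then $\CF$ is admissible with $\nu=0$. Theorem~\ref{van} gives $\mu([\CF]\gamma)=\dim\HH^0(\CF\otimes\CN)_\m>0$, and the last part of Lemma~\ref{moves} applies.

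Otherwise take a prime $v$ with a long leg. Choose a long $i\in\Sigma_v$ with $i^+$ not long if possible. If all legs above $v$ are long, choose $i$ with $\lambda_{i^+}$ minimal. By Lemma~\ref{moves}(iv) and (i), $W(\CF(-Z_i))\subset W(\CF)$. So by induction we may assume $\HH^0(\CF(-Z_i)\otimes\CN)_\m=0$. Then
\[
\HH^0(\pi_*(\CF|_{Z_i})\otimes\CN)_\m\neq0,
\]
and in particular $e>0$ if $i^+\neq i$.

If $v$ has at most two legs, apply the induction hypothesis to the triple in Lemma~\ref{calib}(ii). This suffices, because all constituents of $[\CF_v]$ and $[\CF_v(-Z_i)]$ lie in the $v$-part of $W(\CF)$.

Now let $v$ have at least three legs, and put $\CF'=\pi_*(\CF|_{Z_i})$. Since $\lambda_i>q_i$, Lemma~\ref{push}(i) and \eqref{I2} give
\[
M'_{i^-}\preceq M_{i^-}\otimes\big(M_i\otimes M_{i^+}^{(q_i)}\big)^{(q_{i^-})}.
\]
So $W(\CF')\subset W(\CF)$ by Lemma~\ref{moves}(i) and (ii). We also have $e<q_i\lambda_{i^+}$. If $i^+$ is not long, this gives $c'_{i^-}<q'_{i^-}$, and we conclude by induction and Lemma~\ref{calib}(i).

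If all legs above $v$ are long, let $j$ be the leg after $i^+$. The composition factors of $S^{e-1}$ are $L\otimes P^{(q_iq_{i^+})}$ with $L$ restricted and $h(P)<\lambda_{i^+}\leq\lambda_j$. Filter $P(\CV'_j)$ using $\omega_j$. This filters $\CF'$ by weights that satisfy the hypotheses of the proposition on $X'$. Their sets $W$ lie in $W(\CF')$ by Lemma~\ref{moves}(iii) and (i), and we conclude as before.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By \cite[Lemma 10.4.1]{DS1}, $\rho$ comes from an eigenform $g$ of weight $(k,l)$ and level $U_1(\mathfrak n)$. It is cuspidal because $\rho$ is irreducible. Choose a sufficiently small $U\subset U_1(\mathfrak n)$, and then $\ell$ as above.

For $w\mid\ell$, let $\alpha_w$ be the degeneracy operator that multiplies the exponents of $q$-expansions by $w$. The traces of $g$ and $\alpha_wg$ from level $U_0(w)$ are multiples of $g$. So there is a pair $(y_w,z_w)\neq(0,0)$ such that $(y_w+z_w\alpha_w)g$ has trace zero. The form $\prod_{w\mid\ell}(y_w+z_w\alpha_w)g$ is nonzero by the $q$-expansion principle, and its trace at each $w$ vanishes. Hence $\HH^0(\CA^{k,l})_\m\neq0$.

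By Lemma~\ref{euler} and Proposition~\ref{big}, $\mu(\sigma)>0$ for some $\sigma\in W(\CA^{k,l})$. Write $\sigma=V_{k',l'+1}$ with $2\leq k'_\tau\leq p+1$. For weights in this range, Theorem~\ref{van} gives $\mu(V_{k',l'+1})=\dim\HH^0(\CA^{k',l'})_\m$. If $\sigma_v$ is a character, then $k'_\tau=2$ on $\Sigma_v$, and multiplication by the partial Hasse invariants above $v$ raises these entries to $p+1$. So $\mu(\sigma)$ stays positive when $\sigma_v$ is tensored with $\bigotimes_{\tau\in\Sigma_v}S^{p-1}_{[\tau]}$.

By Proposition~\ref{JH} we may therefore assume that $\sigma$ is a factor of $V_{k,l+1}$. Thus $\mu(V_{k,l+1})>0$. By exactness and Shapiro's lemma, $M^B(U\cap U_0(\ell),V_{k,l+1})_\m\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Choose $F'$ so that a prime witnessing the genericity of $\rho$ splits in it. By the Chebotarev density theorem there are infinitely many such primes, so we can take $\ell$ to be one of them. The weight $\CA^{k,l}$ is admissible. By Theorem~\ref{van}, its cohomology with coefficients in $\WW$ vanishes in each degree $j>\#\{\tau\mid k_\tau\leq1\}$.

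We remove the factors of $\St_\ell$ one at a time, each time adding the operators at $w$ to $\m$. Let $\pi_1,\pi_2$ be the degeneracy maps from level $U_0(w)$. Vanishing with the factor $\St$ at $w$ implies that $\pi_{1*}$ is injective in degree $j$. So a class $y$ of degree $j$ and level prime to $w$ satisfies $(\ell+1)\pi_2^*y=\pi_1^*T_wy$. Applying $\pi_{2*}$ gives
\[
\big(T_w^2-(\ell+1)^2S_w\big)y=0.
\]
By genericity this operator is not in $\m$. This proves the vanishing.

For $2\leq k_\tau\leq p+1$, Nakayama's lemma now shows that the localised $H^1$ of $\mathcal L^k(-D)$ vanishes on the integral model. Hence reduction is surjective on the localised spaces of cusp forms. For a paritious weight the same argument applies to $\CA^{k,l}$ itself.
\end{proof}

\end{document}
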